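\documentclass{amsart}
\usepackage{amssymb,amsmath,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{Thm}{Theorem}
\newtheorem{Co}[Thm]{Corollary}
\newtheorem*{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Schmears and Closed Negatively Curved Manifolds with Nonlinear Fundamental Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hyperbolic groups need not be linear, but the known nonlinear examples have not been realized by closed Riemannian manifolds of negative curvature. We show that in every dimension $n\ge 9$ there is such a manifold whose fundamental group is not linear over any field.

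The main step is an embedding theorem: every compact negatively curved manifold with strictly convex boundary is a domain in a closed negatively curved manifold. Its proof uses a fiber product that resembles the schmear of Guilbault and Mooney, in which two geometries that cannot be identified are compared through a diagonal in their product.
\end{abstract}

\maketitle

\section{Introduction}

Closed negatively curved manifolds are the original source of hyperbolic groups, yet linear representations have so far told the two classes apart. Hyperbolic groups with no faithful representation have been known for two decades. By contrast, whenever linearity has been decided for a closed negatively curved Riemannian manifold, its fundamental group has turned out to be linear. This is so for locally symmetric spaces, for the Gromov--Thurston manifolds \cite{Gi}, and, under mild conditions, for the manifolds produced by Riemannian hyperbolization \cite{On,LR}. One is led to the following.\medskip

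\noindent\textbf{Linearity Question.} \emph{Is the fundamental group of every closed Riemannian manifold of negative sectional curvature linear?}\medskip

In this paper we show that the answer is no. We first review what was known, then describe the strategy, and then state the results.

\subsection{Nonlinear hyperbolic groups}
Kapovich \cite{Ka1} obtained nonlinear hyperbolic groups as quotients of quaternionic hyperbolic lattices. Canary, Stover and Tsouvkas \cite{CST} found amalgams and HNN extensions of these lattices that are nonlinear, and Tholozan and Tsouvkas \cite{TT} gave residually finite examples. Very recently a hyperbolic group that is not even residually finite has been announced \cite{OA}.

There are two earlier results closer to the question. Belegradek's relative hyperbolization \cite{Be1} places nonlinear groups inside hyperbolic fundamental groups of closed aspherical manifolds, but it does not give Riemannian metrics of negative curvature. Kapovich \cite{Ka2} constructed finitely generated discrete isometry groups of negatively curved Hadamard manifolds that are not virtually torsion-free, but these are not cocompact. We know of no earlier closed Riemannian example.

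The nonlinear group we use is one of the HNN extensions of \cite{CST}. Our task is to put it inside a closed manifold.

\subsection{The strategy}
Given two CAT(0) spaces $X_1,X_2$ with actions of the same group, Guilbault and Mooney \cite{GM} consider the diagonal action on $X_1\times X_2$. Its limit set, which they call the \emph{schmear}, lies in $\partial X_1\times\partial X_2\times(0,\infty)$ and projects to both boundaries. For the groups they treat, the point preimages are cells. We use such a diagonal in one lemma, and a second construction of ours resembles the schmear.

The nonlinear group arises by conjugating two elements with different translation lengths, so one cyclic group carries two incompatible geometries. We join them by the diagonals in a family of weighted products. This yields a compact negatively curved manifold with convex boundary.

That boundary must then be closed off. We know how to close off the boundary of a convex cocompact cover $Y$ of an arithmetic real hyperbolic manifold, but our boundary $B$ is not of this kind. So we work with a fiber product, which by analogy we also call a schmear, inside $B\times\partial Y\times(0,\infty)$. This time no group acts on both factors, and the diagonal is cut out by a pair of maps to $\R^m$. We show that certain preimages are cells. It follows that each surgery on $\partial Y$ induces a surgery on the schmear, and we realize the latter in negative curvature. After finitely many surgeries the schmear is empty.

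\subsection{The main results}
From now on ``negatively curved'' refers to the sectional curvature of a smooth Riemannian metric.

\begin{Thm}\label{T:nonlinear}
For every $n\ge9$ there is a closed negatively curved $n$-manifold whose fundamental group is not linear over any field. Indeed, this group has an infinite subgroup whose image under every finite-dimensional representation of the whole group is finite.
\end{Thm}

The two constructions give the next two theorems.

\begin{Thm}\label{T:hnn}
Let $Q$ be a closed orientable negatively curved $d$-manifold. Let $g,h\in\pi_1Q$ represent disjoint simple closed geodesics, of any lengths. Then $\langle\pi_1Q,t\mid tgt^{-1}=h\rangle$ is the fundamental group of a compact negatively curved $(d+1)$-manifold with strictly convex boundary.
\end{Thm}

\begin{Thm}\label{T:closing}
Every compact connected negatively curved $n$-manifold with strictly convex boundary, $n\ge2$, embeds isometrically and $\pi_1$-injectively in a closed negatively curved $n$-manifold.
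\end{Thm}

Aravinda and Farrell \cite{AF} found closed negatively curved manifolds that carry no metric of nonpositive curvature operator. Their obstruction lies in the smooth structure. For our examples it lies in the fundamental group.

\begin{Co}\label{C:operator}
The manifolds of Theorem \ref{T:nonlinear} are not homotopy equivalent to closed manifolds of nonpositive curvature operator.
\end{Co}

\begin{rem}
Theorem \ref{T:hnn} is a smooth relative of Brown's gluing theorem for $2$-complexes \cite{Br}. Theorem \ref{T:closing} is a relative form of Riemannian hyperbolization. Fiber products and arithmetic manifolds with reflections are the tools of hyperbolization \cite{DJ,CD}; see \cite{BRR} for a recent refinement. Ontaneda \cite{On} smooths the resulting singular metrics, and his treatment of cone points produces prescribed ends of finite volume \cite{Be2}. It may well be possible to extract Theorem \ref{T:closing} from his methods. The proof here is independent of them and never passes through a singular metric. We do not claim that the dimension $9$ is optimal, and we do not decide whether our groups are residually finite.
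\end{rem}

\section{Examples}

Two simple cases show what the constructions do.

\begin{example}[Two lengths]
Let $\Z$ translate two lines by $\ell_0$ and $\ell_1$, and give their product the metric $(1-s)dx^2+s\,dy^2$. The diagonal action translates an invariant line by $\sqrt{(1-s)\ell_0^2+s\ell_1^2}$. As $s$ goes from $0$ to $1$, the first action is deformed into the second. Lemma \ref{L:diagonal} shows that this deformation can be thickened without losing negative curvature.
\end{example}

\begin{example}[Closing a surface]
Let $M$ be a negatively curved surface with funnel ends, and divide its circles at infinity into edges. At each vertex we join copies of $M$ by hyperbolic strips. Each circle at infinity of the new surface then runs only over copies of one edge. We identify it with the circle at infinity of a funnel in a cover of a closed hyperbolic surface. A long initial part of this funnel embeds in a finite cover, and what lies beyond it there serves as a cap. In dimension $n$ there are $n$ such rounds, and the schmear records the boundary after each.
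\end{example}

\section{Preliminaries}

Second fundamental forms $\II$ are taken so that spheres bounding balls are positive. The principal curvatures are $\lambda_1\le\lambda_2\le\cdots$, and $x^-=\max(-x,0)$. Note that $\lambda_2>0$ as soon as $\II$ is positive definite on a hyperplane.

The level sets of a metric $dr^2+g_r$ have $\II=\frac12\partial_rg_r$. Every plane is spanned by vectors $v$ and $\cos\alpha\,u+\sin\alpha\,\partial_r$, with $u,v$ orthonormal and tangent to a level set. Its curvature is
\begin{equation}\label{E:curv}
\cos^2\!\alpha\,\bigl(K_{g_r}(u,v)-\det\II|_{u,v}\bigr)+\sin^2\!\alpha\,\bigl(|\II v|^2-\partial_r\II(v,v)\bigr)+2\sin\alpha\cos\alpha\cdot\mathrm{Cod},
\end{equation}
where $\mathrm{Cod}$ is a component of $d^\nabla\II$.

\subsection{Making a Boundary Convex}
The hypothesis of the next lemma is modeled on the curvature bound of Alexander, Berg and Bishop \cite{ABB}.

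\begin{lemma}\label{L:convex}
Let $M$ be a compact negatively curved manifold of dimension at least $3$. Suppose that at every boundary point
\begin{equation}\label{E:good}
\lambda_1^-\lambda_2^-<-K(P)\qquad\text{for all planes $P$ tangent to $\partial M$.}
\end{equation}
Then one can add a collar to $M$ and obtain a negatively curved manifold with strictly convex boundary.
\end{lemma}

\begin{proof}
Split $\II=\II_+-\II_-$ into its positive and negative parts. The mixed determinant of two nonnegative forms on a plane is nonnegative. Hence, for $0\le s\le1$,
\[
\det\II|_P-\det(\II+s\II_-)|_P\le\det\II_-|_P\le\lambda_1^-\lambda_2^-.
\]
Choose a smooth form $\beta>\II_-$ on $\partial M$ so close to $\II_-$ that
\[
\Delta_s(P):=\det\II|_P-\det(\II+s\beta)|_P<-K(P)
\]
for all $P$ and $s$. Then $\II+\beta>0$, and $\beta\ge\eta g$ for some $\eta>0$.

Extend the metric in any way to a collar $0\le r\le\delta$, where it reads $dr^2+g_r$. Replace $g_r$ by $g_r+2\Theta(r)\beta$, where $\Theta(0)=0$ and $\Theta'=e^{1-\delta/r}$. Put $s=\Theta'(r)$, so that $\Theta\le\delta$ and $\Theta''\ge s/\delta$. By \eqref{E:curv}, the new curvature of a plane is at most
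\[
\bigl[K+\cos^2\!\alpha\,\Delta_s(u,v)\bigr]+s\Bigl(C|\sin\alpha|-\frac\eta\delta\sin^2\!\alpha\Bigr)+O(\delta).
\]
Here $K$ is the curvature of the corresponding plane at $r=0$, and $C$ is independent of $\delta$.

There is $\alpha_0>0$ such that the bracket is bounded above by a negative constant when $|\sin\alpha|\le\alpha_0$. The middle term is at most $C^2\delta/4\eta$, so these planes are negatively curved for small $\delta$. When $|\sin\alpha|\ge\alpha_0$ and $\delta$ is small, the middle term outweighs $\Delta_s=O(s)$, and the curvature is at most $K+O(\delta)<0$. Finally, the new boundary has second fundamental form $\II+\beta+O(\delta)>0$.
\end{proof}

\subsection{Conformally Compact Manifolds}
Let $M$ be the interior of a compact manifold $\overline M$, not necessarily connected, and let $\rho$ be a defining function for its boundary. A metric $g$ on $M$ is \emph{conformally compact} if $\rho^2g$ extends to a smooth Riemannian metric on $\overline M$. Such a metric is complete. In this setting $\partial M$ denotes the boundary of $\overline M$, and $M$ is closed when $\partial M$ is empty. A hyperbolic manifold is conformally compact exactly when it is convex cocompact.

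\begin{lemma}\label{L:funnel}
A compact negatively curved manifold with strictly convex boundary $B$ embeds isometrically in a negatively curved conformally compact manifold with boundary diffeomorphic to $B$.
\end{lemma}

\begin{proof}
Enlarge the manifold slightly, so that the original one is $\{u\le0\}$ and $du\ne0$, $\Hess u>0$ on $\{0\le u\le\delta\}$. Choose a smooth convex function $f$ on $(-\infty,\delta)$ that vanishes for $u\le0$ and equals $-\log(\delta-u)$ plus a constant near $\delta$. The metric $e^{2f(u)}g$ on $\{u<\delta\}$ is conformally compact. Its curvature $\widetilde K$ satisfies
\[
e^{2f}\widetilde K(P)=K(P)-f'\tr_P\Hess u-f''\bigl|du|_P\bigr|^2-(f')^2\bigl(|du|^2-\bigl|du|_P\bigr|^2\bigr)<0.\qedhere
\]
\end{proof}

The following is a form of the warping trick of Farrell and Jones \cite{FJ}.

\begin{lemma}\label{L:splice}
Let $g_0,g_1$ be conformally compact metrics for the same $\overline M$, with $g_0$ negatively curved. There is a negatively curved metric that equals $g_0$ on any prescribed compact subset of $M$ and equals $g_1$ near $\partial M$.
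\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff function equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Put $s=\chi(\eta\log\rho)$ and $g=(1-s)g_0+sg_1$. Where $s\neq0$ we have $\rho\le e^{-1/\eta}$. At such a point, magnify the coordinates of $\overline M$ by $1/\rho$. Up to a $C^2$ error $O(\rho+\eta)$, the metric $g$ becomes a Euclidean metric divided by the square of an affine function. Its curvature is therefore $-|d\rho|^2_{\rho^2g}+O(\rho+\eta)$, which is negative for small $\eta$.
\end{proof}

\subsection{Notes on Lattices}
The isometries of $\Hy^m$ given by matrices over $\Z[\sqrt2]$ that preserve $x_1^2+\dots+x_m^2-\sqrt2\,x_0^2$ form a cocompact arithmetic lattice. It contains the group $F\cong(\Z/2)^m$ generated by the coordinate reflections $r_1,\dots,r_m$. Fix a torsion-free normal subgroup $\Pi$ of finite index. Then $F$ acts on the closed manifold $H=\Hy^m/\Pi$.

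\begin{Theorem}[Separability \cite{BHW}]
Every convex cocompact subgroup of $\Pi$ is an intersection of finite index subgroups of $\Pi$.
\end{Theorem}

We use this through Scott's criterion \cite{Sc}: a compact subset of the cover associated to a separable subgroup embeds in some intermediate finite cover.

\begin{Theorem}[Superrigidity \cite{Co,GS}]
Let $\Gamma$ be a cocompact lattice in $\Sp(2,1)$, and let $\ell$ denote translation length in quaternionic hyperbolic space. For every representation $\varrho$ of $\Gamma$ over a local field there is $c\ge0$ such that $\varrho(\gamma)$ has spectral radius $e^{c\ell(\gamma)}$ for all $\gamma\in\Gamma$.
\end{Theorem}

Indeed, over a nonarchimedean field the image is bounded. Over $\R$ or $\mathbb C$ the representation is the product of a continuous representation of $\Sp(2,1)$ and a commuting representation with bounded image; see \cite{CST}.

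\section{The Diagonal of Two Tubes}

This section proves Theorem \ref{T:hnn}. Let $\gamma_0,\gamma_1\subset Q$ be the two geodesics, and write $g_Q$ for the metric.

\begin{lemma}\label{L:diagonal}
For all small $\varepsilon$ there is a smooth path $g_s$, $0\le s\le1$, of negatively curved metrics with strictly convex boundary on $N=S^1\times D^{d-1}$ such that, for $i=0,1$, $(N,g_i)$ is isometric to the $\varepsilon$-tube about $\gamma_i$. The isometries respect the orientations of the core circles.
\end{lemma}

\begin{proof}
Identify $\gamma_0$ with $\gamma_1$ at constant speed. Cover this identification by a linear isomorphism of their normal bundles, which are trivial. The normal exponential maps turn it into a diffeomorphism $\Phi$ between neighborhoods of $\gamma_0$ and $\gamma_1$.

Consider the graph of $\Phi$ in $Q\times Q$ with the metric $(1-s)g_Q\oplus sg_Q$, where $0<s<1$. Its lift to the universal cover is invariant under the diagonal action of $(g,h)$. The induced metric is $g_s=(1-s)g_Q+s\Phi^*g_Q$, and $\gamma_0$ is a geodesic for it.

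Let $P$ be a plane tangent to the graph at a point over $\gamma_0$. It projects isomorphically to both factors, so its curvature in the product is negative. It also contains a nonzero vector $v$ whose first component is normal to $\gamma_0$. The geodesic of the product with initial vector $v$ stays in the graph for a while, so $\II(v,v)=0$. By the Gauss equation, the intrinsic curvature of $P$ is at most its curvature in the product.

Thus $g_s$ is negatively curved along $\gamma_0$ for every $s\in[0,1]$, and by compactness on a fixed neighborhood of $\gamma_0$. For small $\varepsilon$ the $\varepsilon$-tubes about $\gamma_0$ in the metrics $g_s$ are strictly convex and vary smoothly with $s$. Identify them by an isotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:hnn}]
We build a slab with two stubs and connect the stubs by a neck.

\emph{The slab.} Let $b$ be the distance to $\gamma_0\cup\gamma_1$, and take $\varepsilon$ so small that the $3\varepsilon$-tubes are embedded and disjoint. For $0<b<3\varepsilon$, the form $\Hess b$ is positive definite on $\ker db$. In the $(b,\tau)$-plane choose a smooth curve that runs along $\tau=1$ for $b\ge2\varepsilon$, bends monotonically upward, and runs along $b=\varepsilon$ for $\tau\ge2$. Let $W\subset Q\times[0,3]$ be the region below and to the left of it. So $W$ is $Q\times[0,1]$ with a stub over each tube.

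First give $W$ the product metric. Along the upper boundary, let $\nu\ge0$ be the $b$-component of the outward normal. On the hyperplane $db=d\tau=0$ of the boundary we have $\II=\nu\Hess b$, while $\II=0$ where $b>2\varepsilon$. So at each point of the upper boundary one of two things happens.
\begin{enumerate}
\item $\nu>0$, and then $\lambda_2>0$.
\item $\nu=0$. Then $\lambda_2\ge0$ and the boundary is tangent to $Q$, so \eqref{E:good} holds.
\end{enumerate}
Both $\lambda_2>0$ and \eqref{E:good} are open conditions.

Now give $W$ the metric $d\tau^2+w^2g_Q$ with $w=1+\kappa e^{-\tau}$. It is negatively curved because $w''>0$. For small $\kappa>0$, compactness shows that \eqref{E:good} holds on the upper boundary. The bottom $Q\times\{0\}$ is strictly convex.

\emph{The neck.} On $N\times[3,T]$ consider $d\tau^2+w(\tau)^2g_{s(\tau)}$. We choose $w>0$ with $w''>0$, equal to $1+\kappa e^{-\tau}$ near $3$ and to $1+\kappa e^{\tau-T-3}$ near $T$. We also require $w$ to be a multiple of $e^{-a\tau}$ on an interval of prescribed length $L$, where $a>0$ does not depend on $L$. To obtain such a $w$, continue each of the two germs convexly to an exponential, prolong these until they take the same very small value, and round off the corner. Let $s$ pass from $0$ to $1$ on the interval of length $L$, with $s',s''=O(1/L)$.

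Where $s$ is constant, the metric is a negatively curved warped product. On the interval, \eqref{E:curv} bounds the curvature by
\[
-a^2+O(1/L)-c\,\frac{\cos^2\alpha}{w^2}+\frac CL\,\frac{|\cos\alpha|}{w}\le-a^2+O(1/L),
\]
where $c,C>0$ depend only on the path $g_s$. This is negative for large $L$. Along $\partial N\times[3,T]$ the form $\II$ is positive definite on the hyperplane tangent to $\partial N$, so $\lambda_2>0$.

Glue the ends of the neck to the ends of the stubs. The result is a compact negatively curved manifold that satisfies \eqref{E:good}, and its fundamental group is the required HNN extension. Apply Lemma \ref{L:convex}.
\end{proof}

\section{The Schmear}

Fix a nonempty closed $(n-1)$-manifold $B$, $n\ge2$, with a smooth triangulation whose vertices are $1,\dots,m$. Note that $m>n$. For $I\subset\{1,\dots,m\}$ we always write $J$ for the complement. The symbols $\R^I$, $\Hy^I$ and $F_I$ denote the corresponding coordinate subspaces and the subgroup generated by the $r_i$, $i\in I$. Let $\one_I$ be the indicator vector of $I$. If $I$ spans a simplex, $\sigma_I$ is its interior.

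\subsection{Preimages Are Cells}
We need a smooth substitute for barycentric coordinates.

\begin{prop}\label{P:cells}
There is a smooth map $p:B\to[0,\infty)^m$ with $p_i>0$ exactly on the open star of $i$, and with the following properties for every simplex $\sigma_I$.
\begin{enumerate}
\item The map $p/|p|$ takes $\sigma_I$ diffeomorphically onto the open positive orthant of the unit sphere of $\R^I$.
\item Let $S_I$ be the set where the $p_i$, $i\in I$, are equal and positive, and put $\psi=|p_J|/p_i$ on $S_I$. Near the point $b_I=S_I\cap\sigma_I$, the set $S_I$ is a submanifold of dimension $r=n-|I|$. In coordinates $x\in\R^r$ centered at $b_I$, the function $\psi$ has positive radial derivative for small $x\ne0$.
\end{enumerate}
In particular, for small $\varepsilon$ the set $\{\psi\le\varepsilon\}$ is a small star-shaped smooth $r$-cell.
\end{prop}

\begin{proof}
Fix a metric on $B$. The barycentric coordinate $t_i$ is Lipschitz, smooth on each closed simplex, and comparable to the distance from the complement of the open star $U_i$. Let $d_i$ be a regularized distance \cite[Chapter VI, \S2]{St}. It is smooth on $U_i$, comparable to $t_i$, and satisfies $|\nabla^kd_i|\le C_kt_i^{1-k}$. For small $\delta>0$ put
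\[
u_i(x)=\int_{T_xB}t_i\bigl(\exp_x(\delta d_i(x)y)\bigr)\,\chi(|y|)\,dy,\qquad x\in U_i,
\]
where $\chi(|y|)$ is a smooth probability density on the unit ball. In what follows, constants $C$ do not depend on $\delta$. We have $|u_i-t_i|\le C\delta t_i$, and each derivative of $u_i$ is bounded by a multiple of a power of $1/t_i$. So $p_i=e^{-1/u_i}$, extended by zero, is smooth on $B$.

Let $x$ lie in a closed top simplex $\omega$ and let $v\in T_xB$. For vertices $j$ of $\omega$ write $v_j=d(t_j|_\omega)(v)$. Then $\sum v_j=0$, and $|v|$ is comparable to $\sum|v_j|$. We claim that if $t_i(x)>0$, then
\begin{equation}\label{E:du}
|du_i(v)-v_i|\le C\delta|v|+C\sum_{t_j(x)\le C\delta t_i(x)}|v_j|.
\end{equation}
Indeed, $du_i(v)$ is an average of numbers $dt_i(v')$, where $v'$ is based within $C\delta t_i(x)$ of $x$ and differs from $v$ by at most $C\delta|v|$. If $v'$ is based in the top simplex $\omega'$, then every vertex $j$ of $\omega$ outside $\omega'$ has $t_j(x)\le C\delta t_i(x)$. The smooth functions $t_i|_\omega$ and $t_i|_{\omega'}$ agree on the face $\omega\cap\omega'$, and \eqref{E:du} follows.

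Next suppose that $t_i(x)>0$ and $d\log p_i(v)=\lambda$ for all $i\in I$, with $\lambda$ independent of $i$. We claim that
\begin{equation}\label{E:trans}
|v|\le C\sum_{j\notin I}|v_j|.
\end{equation}
The hypothesis says $du_i(v)=\lambda u_i^2$. Put $\mu=|\lambda|\max_{i\in I}u_i^2$ and $e=\delta|v|+\delta\mu+\sum_{j\notin I}|v_j|$. Treating the $i\in I$ in order of increasing $t_i(x)$, we get $|v_i-\lambda u_i^2|\le Ce$ from \eqref{E:du} by induction. Since $\sum v_j=0$, it follows that $\mu\le Ce$, and then $|v|\le Ce$. For small $\delta$ this gives \eqref{E:trans}.

By \eqref{E:trans}, $p/|p|$ is an immersion on $\sigma_I$. It is a proper map to a simply connected manifold of the same dimension, so (1) holds. It follows that near $b_I$ the set $S_I$ is a submanifold transverse to $\sigma_I$.

For (2), let $V$ be the radial field of the coordinates $x$, and put $t_*=\max_{j\in J}t_j$. In a top simplex containing $\sigma_I$ we have $V_j=t_j+O(|x|^2)$ for $j\in J$. So \eqref{E:trans} gives $|V|\le Ct_*$ near $b_I$, and in particular $|x|=O(t_*)$. By \eqref{E:du},
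\[
du_j(V)\ge t_j-C\delta t_*-O(t_*^2)\qquad(j\in J,\ t_j>0).
\]
Now $V|p_J|^2=\sum_j\theta(u_j)\,du_j(V)$, where $\theta(u)=2u^{-2}e^{-2/u}$ is increasing near $0$. Let $u_*$ be the largest of the $u_j$, $j\in J$. If $\delta$ is small enough, then near $b_I$ this sum is at least $\theta(u_*)t_*/4$. On the other hand $|p_J|^2\le m\,u_*^2\theta(u_*)$. Hence $V\log|p_J|\to\infty$ as $x\to0$, while $V\log p_i$ stays bounded for $i\in I$. This proves (2).

For the last statement, note that $\{\psi\le1\}$ is compact and that $\psi$ vanishes only at $b_I$.
\end{proof}

\subsection{The Construction}
A \emph{mirrored manifold} is a conformally compact hyperbolic $m$-manifold $Y$ with an isometric action of $F$ and an equivariant local isometry $\pi:Y\to H$, subject to one condition. The fixed set of each $r_i$ must be a hypersurface, the $i$th \emph{mirror}, which separates $Y$ into a positive and a negative side. The two sides are exchanged by $r_i$ and preserved by every other $r_j$. It follows that the mirrors meet orthogonally.

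Let $Y^I$ be the intersection of the mirrors with indices in $J$. It is totally geodesic of dimension $|I|$, and the positive unit normals of these mirrors give it a parallel normal frame. We say $Y$ has \emph{level} $k$ if $Y^I$ is compact whenever $|I|\le k$. For instance, $\Hy^m$ has level $0$.

Let $Y$ have level $k\ge0$. A \emph{defining map} is a smooth $\varphi:\partial Y\to\R^m$ such that each $\varphi_i$ has the appropriate sign on either side of the $i$th mirror and vanishes transversally along it. These conditions are local and convex. At each point, at least $k+1$ coordinates of $\varphi$ are nonzero. The \emph{schmear} of $B$ and $\partial Y$ is
\[
\Lambda(Y)=\bigl\{(b,y,s)\in B\times\partial Y\times(0,\infty)\bigm|\varphi(y)=s\,p(b)\bigr\}.
\]
The coordinate $s$ is determined by the other two, and we usually omit it.

\begin{lemma}\label{L:schmear}
$\Lambda(Y)$ is a closed smooth $(n-1)$-manifold whose diffeomorphism type does not depend on $\varphi$. Moreover $\Lambda(\Hy^m)\cong B$, and $\Lambda(Y)$ is empty if $Y$ has level $n$.
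\end{lemma}

\begin{proof}
Consider a solution with $b\in\sigma_I$. By Proposition \ref{P:cells}(1), varying $b$ within $\sigma_I$ and varying $s$ moves $sp(b)$ in every direction of $\R^I$. Also $\varphi_J(y)=0$, so $d\varphi_J$ is onto $\R^J$. Hence $0$ is a regular value of $\varphi-sp$. The solution set is compact because $p$ and $\varphi$ never vanish.

Two defining maps are joined by a segment of defining maps, so Ehresmann's theorem gives the independence. For $\Hy^m$ take $\varphi$ to be the inclusion of the unit sphere; the schmear is then the graph of $p/|p|$. Finally, $p$ never has more than $n$ nonzero coordinates.
\end{proof}

\section{Closing Up}

For a Riemannian manifold $V$, write $V\ltimes\Hy^r$ for $V\times\Hy^r$ with the metric $\cosh^2(d)\,g_V+g_{\Hy^r}$, where $d$ is the distance to the origin of $\Hy^r$. If $V$ is hyperbolic or $1$-dimensional, then $V\ltimes\Hy^r$ is hyperbolic.

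\begin{prop}\label{P:step}
Let $Y$ be a mirrored manifold of level $k<n$. Let $M$ be a negatively curved conformally compact $n$-manifold with $\partial M\cong\Lambda(Y)$, and let $C\subset M$ be a compact domain. Then there are a mirrored manifold $Y'$ of level $k+1$ and a negatively curved conformally compact $n$-manifold $M'$ such that $\partial M'\cong\Lambda(Y')$ and $M'$ contains an isometric copy of $C$.
\end{prop}

\begin{proof}
We work with all $I$ of cardinality $k+1$ at once, and mostly suppress $I$ from the notation.

\emph{Step 1: the ends of $Y^I$.} Since $Y$ has level $k$, the closed $k$-manifold $\partial Y^I$ misses the $i$th mirror for every $i\in I$. So the manifolds $\partial Y^I$ are pairwise disjoint, and
\[
\partial Y^I=\bigsqcup_{f\in F_I}fA,
\]
where $A$ is the part on the positive side of all the mirrors with indices in $I$.

The normal exponential map $Y^I\ltimes\Hy^J\to Y$ is a local isometry. Near $\partial Y^I$ it extends to a local diffeomorphism of compactifications, which is injective on $\partial Y^I$. It is therefore an embedding near $\partial Y^I$. In particular, the orthogonal group of $\R^J$ acts on a neighborhood of $A$ in $\overline Y$ by rotating $\Hy^J$.

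Choose an equivariant tubular neighborhood of $A$ in $\partial Y$. It has coordinates $(a,z)\in A\times\R^J$, and we may take $z_j>0$ on the positive side of the $j$th mirror. By equivariance, a point $(a,z)$ with $z\ne0$ is the endpoint of the normal ray with direction $z/|z|$ from a point $e(a,|z|)\in Y^I$. Put $E_\varepsilon=e(A\times(0,\varepsilon))$. As $\varepsilon\to0$, the closures of the regions $E_\varepsilon\ltimes\Hy^J$ form a neighborhood basis of $A$ in $\overline Y$.

By Lemma \ref{L:schmear} we may choose the defining map so that, for $f\in F_I$ and small $z$,
\[
\varphi\bigl(f(a,z)\bigr)=f\one_I+z.
\]

\emph{Step 2: making $M$ hyperbolic near $A$.} The schmear has no points over a small neighborhood of $fA$ if $f\ne1$. The same holds for $A$ itself if $I$ does not span a simplex. If $I$ does span a simplex, then the part of $\Lambda(Y)$ over $\{|z|\le\varepsilon\}$ is $A\times\{\psi\le\varepsilon\}$, in the notation of Proposition \ref{P:cells}. So $A$ sits in $\partial M$ and has a neighborhood there with coordinates $(a,x)\in A\times\R^r$, where $r=n-k-1$.

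Fix a coordinate subspace $\R^r\subset\R^J$. In the compactification of $E_\varepsilon\ltimes\Hy^r$, the boundary near $A$ has coordinates $(a,z)\in A\times\R^r$. Set $x=z$, and extend this by collars to an identification with a neighborhood of $A$ in $\overline M$. By Lemma \ref{L:splice} we may change the metric of $M$ outside $C$ so that these identifications are isometries near each $A$.

Now fix $\varepsilon$ so small that the regions $E_{2\varepsilon}\ltimes\Hy^r$ are isometrically embedded in $M\setminus C$ and pairwise disjoint. We ask the same of the regions $fE_{2\varepsilon}\ltimes\Hy^J$ in $Y$.

\emph{Step 3: the caps.} The map $\pi$ makes each component of $Y^I$ a convex cocompact cover of a component of the fixed set of $F_J$ in $H$. The latter is a closed totally geodesic submanifold, and its normal bundle is the sum of the lines reversed by the $r_j$, $j\in J$. The covering factors through a finite cover on which all these lines are oriented, compatibly with the normal frame of $Y^I$.

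By separability and Scott's criterion, applied to each component, the compact set $Y^I\setminus F_IE_{\varepsilon/2}$ embeds in a disjoint union of further finite covers. Remove from this closed manifold the interior of $Y^I\setminus F_IE_\varepsilon$, and call the result $Z$.

The compact manifold $Z$ has a boundary collar isometric to the disjoint union of the sets $c(E_\varepsilon\setminus E_{\varepsilon/2})$, $c\in F_I$. We call these the \emph{legs} of $Z$. The normal exponential map gives an $F_J$-equivariant local isometry $\pi_Z:Z\ltimes\Hy^J\to H$, which agrees with $\pi$ over the legs.

\emph{Step 4: the manifold $Y'$.} Take copies $Y_c$ of $Y$, indexed by $c\in F$, and delete all the regions $fE_\varepsilon\ltimes\Hy^J$ from each. For every $I$ and every $(c',f)\in F_J\times F_I$, glue in a copy of $Z\ltimes\Hy^J$ as follows. The part over the leg $c\in F_I$ takes the place of $fE_\varepsilon\ltimes\Hy^J$ in $Y_{cc'}$, by means of the isometry $fc^{-1}$. Each deleted region is used exactly once. The result $Y'$ is hyperbolic and conformally compact.

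Map $Y_c$ to $H$ by $c\circ\pi$, and map the piece $(c',f)$ by $c'f\circ\pi_Z$. These maps agree over the legs because $F$ is abelian, so they define a local isometry $Y'\to H$.

The action of $F$ on each $Y_c$ extends to $Y'$: the subgroup $F_I$ changes the index $f$, and $F_J$ acts on the factor $\Hy^J$. The map to $H$ is equivariant. For $i\in I$, the piece $(c',f)$ lies on the same side of the $i$th mirror as $fA$. For $j\in J$, the sides are read off from $\Hy^J$. Thus $Y'$ is mirrored. It has level $k+1$, since every end of every $Y^I$ has been replaced by a compact manifold.

\emph{Step 5: the manifold $M'$.} Take copies $M_c$ of $M$, indexed by $c\in F$. For each $I$ that spans a simplex, delete $E_\varepsilon\ltimes\Hy^r$ from every copy. For each $c'\in F_J$ glue in a copy of $Z\ltimes\Hy^r$, with the part over the leg $c$ going into $M_{cc'}$. The result $M'$ is negatively curved and conformally compact, and it contains $C$.

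The boundary $\partial M'$ is obtained from the copies of $\Lambda(Y)$ by deleting the sets $A\times\{|x|<\varepsilon\}$ and gluing in the copies of $Z\times S^{r-1}$ by polar coordinates. When $r=0$, the components $A$ simply disappear.

It remains to compute $\Lambda(Y')$. Extend the function $e(a,t)\mapsto t$ from the legs to a smooth function $\rho:Z\to(0,\varepsilon]$. The boundary at infinity of the piece $(c',f)$ consists of pairs $(\zeta,\vartheta)$, with $\zeta\in Z$ and $\vartheta$ a unit vector in $\R^J$. We extend $\varphi$ over it by
\[
\varphi(\zeta,\vartheta)=f\one_I+\rho(\zeta)\vartheta.
\]
This gives a defining map for $Y'$.

A piece contributes to the schmear only if $f=1$ and $I$ spans a simplex. Its contribution is then
\[
\bigl\{(b,\zeta)\in S_I\times Z\bigm|\psi(b)=\rho(\zeta)\bigr\}.
\]
By Proposition \ref{P:cells}(2), radial projection identifies this set with $Z\times S^{r-1}$. So $\Lambda(Y')$ has the same description as $\partial M'$, with the cell $\{\psi<\varepsilon\}$ in place of the ball $\{|x|<\varepsilon\}$. A radial diffeomorphism supported in the coordinate neighborhood carries one to the other. Hence $\partial M'\cong\Lambda(Y')$.
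\end{proof}

\begin{proof}[Proof of Theorem \ref{T:closing}]
Let $C$ be the given manifold, and assume that its boundary $B$ is nonempty. By Lemmas \ref{L:funnel} and \ref{L:schmear}, $C$ lies in a negatively curved conformally compact manifold with boundary $\Lambda(\Hy^m)$. Apply Proposition \ref{P:step} $n$ times. The last mirrored manifold has level $n$, so its schmear is empty, and the last negatively curved manifold is closed. Take a component that contains a copy of $C$. Since $C$ is locally convex there, its inclusion is $\pi_1$-injective \cite[Proposition II.4.14]{BH}.
\end{proof}

\section{Nonlinear Fundamental Groups}

\begin{lemma}\label{L:lattice}
There is a closed quaternionic hyperbolic $8$-manifold with two disjoint simple closed geodesics of different lengths.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be a torsion-free cocompact lattice in $\Sp(2,1)$. A shortest closed geodesic $\gamma$ in the quotient is simple; let $g\in\Gamma_0$ represent it. Choose $a\in\Gamma_0$ such that $aga^{-1}$ does not commute with $g$. By residual finiteness, these two elements still fail to commute in some finite quotient $q(\Gamma_0)$.

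The subgroup $\Gamma=q^{-1}\langle q(g)\rangle$ contains $g$ but not $aga^{-1}$. In the corresponding cover, the preimage of $\gamma$ therefore has one component of degree $1$ and another of larger degree.
\end{proof}

Let $Q$ be this manifold, which is orientable. Let $\Gamma=\pi_1Q$, and let $g,h\in\Gamma$ represent the two geodesics. Put
\[
G=\langle\Gamma,t\mid tgt^{-1}=h\rangle.
\]
The next lemma is the argument of \cite{CST}, included for completeness.

\begin{lemma}\label{L:nonlinear}
In every finite-dimensional representation $\varrho$ of $G$, over any field, $\varrho(\Gamma)$ is finite.
\end{lemma}

\begin{proof}
We may assume the field is finitely generated. Suppose some $\varrho(\gamma)$, $\gamma\in\Gamma$, has an eigenvalue $\lambda$ that is not a root of unity. After adjoining $\lambda$, the field embeds in a local field in which $|\lambda|\ne1$ \cite[Lemma 4.1]{Ti}. The constant $c$ of the Superrigidity Theorem is then positive. But $\varrho(g)$ and $\varrho(h)$ are conjugate, so $c\ell(g)=c\ell(h)$. This is a contradiction.

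So all eigenvalues of elements of $\varrho(\Gamma)$ are roots of unity. They have bounded degree over a finitely generated field, so there are only finitely many. By Burnside's trace argument, $\Gamma$ acts through a finite group on each absolutely irreducible composition factor. Thus $\varrho(\Gamma)$ is virtually unipotent, and it is finite because $\Gamma$ has property (T).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:nonlinear}]
By Theorem \ref{T:hnn}, $G$ is the fundamental group of a compact negatively curved $9$-manifold with strictly convex boundary. By Theorem \ref{T:closing}, $G$ embeds in $\pi_1X_9$ for a closed negatively curved $9$-manifold $X_9$.

Given $X_n$, the manifold $X_n\times[-1,1]$ with the metric $\cosh^2(\tau)\,g_{X_n}+d\tau^2$ is negatively curved and has strictly convex boundary. Theorem \ref{T:closing} gives a closed negatively curved manifold $X_{n+1}$ whose fundamental group contains $\pi_1X_n$.

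Thus $\Gamma\le G\le\pi_1X_n$ for every $n\ge9$, and Lemma \ref{L:nonlinear} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:operator}]
Suppose $X$ is closed, has nonpositive curvature operator, and has $G\le\pi_1X$. The inclusion of $\Gamma$ is induced by a harmonic map $Q\to X$ \cite{ES}. By Corlette's theorem \cite{Co}, a harmonic map from a closed quaternionic hyperbolic manifold of dimension at least $8$ to a manifold of nonpositive curvature operator is totally geodesic. Since $Q$ is locally irreducible and the map is not constant, it multiplies all lengths by the same positive number.

The geodesics representing $g$ and $h$ are therefore sent to freely homotopic closed geodesics of different lengths. This is impossible in nonpositive curvature.
\end{proof}

\end{document}
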